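# Shen's range for the $L^p$ Dirichlet problem on Lipschitz domains is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shen proved that the $L^p$ Dirichlet problem for a real symmetric constant-coefficient elliptic system on a Lipschitz domain in $\mathbb R^d$, $d\ge4$, is solvable for $2-\varepsilon<p<\frac{2(d-1)}{d-3}+\varepsilon$. For systems of order $2m$, the upper endpoint was known to be sharp when $d\le 2m+1$, which excludes all second-order systems. We prove sharpness in all remaining cases. We also show that the Lamé system has unbounded solutions with smooth data on Lipschitz domains of high dimension.

## 1. Introduction

We consider operators $L$ of order $2m$, acting on vector-valued functions and defined by a bilinear form
$$\mathcal E(u,v)=\int \mathbf A\nabla^m u\cdot\nabla^m v ,$$
where $\mathbf A$ is constant, real, symmetric and positive definite. Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain and $\mathcal N$ the nontangential maximal function. The problem $(D)_p$ asks for a solution of $Lv=0$ with prescribed Dirichlet data and $\mathcal N(\nabla^{m-1}v)\in L^p(\partial\Omega)$.

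### Known results

- $(D)_2$ is uniquely solvable, and for smooth data the solution satisfies $\mathcal N(\nabla^m v)\in L^2(\partial\Omega)$ [3, 6, 14, 17].
- For $d=3$, $(D)_p$ is solvable for all $p\ge2$, and the Agmon–Miranda maximum principle holds [2, 13, 17].
- For $d\ge4$, Shen [15, 16] proved solvability for
$$2-\varepsilon<p<\frac{2(d-1)}{d-3}+\varepsilon,\qquad \varepsilon=\varepsilon(L,\Omega)>0. \tag{1}$$
Larger ranges are known for particular operators [4, 16].
- For $m\ge2$ and $4\le d\le 2m+1$, the upper endpoint in (1) is sharp. For $d\ge 2m+2$, the corresponding polyharmonic examples give failure only for $p>2m/(m-1)$ [8, 13, 16].
- Unbounded solutions near conical points are known for equations with complex coefficients [12] and for a real fourth-order equation in $d\ge8$ [11]. Li [9] recently constructed unbounded solutions of the polyharmonic Dirichlet problem on non-Lipschitz domains of high dimension.

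To my knowledge, the sharpness of (1) has remained open for $d\ge2m+2$. This includes second-order systems in every dimension $d\ge4$.

### New results

Put $n=d-1$ and let $\mathbb M$ be the space of $2\times n$ matrices with $u_{12}=u_{21}$. For $\mathbb M$-valued $u$, set $(\operatorname{Div}u)_i=\sum_{j=1}^n\partial_ju_{ij}$ for $i=1,2$. For $\alpha>0$, let $L_\alpha$ be the operator with form
$$\int\nabla^mu\cdot\nabla^mv+\alpha\,\nabla^{m-1}\operatorname{Div}u\cdot\nabla^{m-1}\operatorname{Div}v. \tag{2}$$
This is a system of $2d-3$ equations in the class above. It makes sense on both $\mathbb R^n$ and $\mathbb R^d$. Write
$$M_r(u)=\Big(r^{-d}\int_{\Omega\cap B_r}|u|^2\Big)^{1/2}.$$

**Theorem 1.** *Let $m\ge1$, $d\ge2m+2$ and $\beta>m-\frac{d-1}2$. There exist $\alpha>0$, a bounded Lipschitz domain $\Omega\subset\mathbb R^d$ with $0\in\partial\Omega$, and a real $f\in C_c^\infty(\Omega)$ such that the solution $u\in H_0^m(\Omega)$ of $L_\alpha u=f$ satisfies, for some $c>0$,*
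$$M_r(u)\ge c\,r^\beta\quad\text{for all small }r. \tag{3}$$

**Corollary 2.** *Let $m\ge1$, $d\ge 2m+2$, and*
$$p>\frac{2(d-1)}{d-3},\qquad q>\frac{2d}{d-1},\qquad s>\frac{2d}{d-2m-1}.$$
*One can choose $\alpha,\Omega,f$ so that $\nabla^mu\notin L^q(\Omega)$, $u\notin L^s(\Omega)$, and $(D)_p$ for $L_\alpha$ has no solution for the Dirichlet data of some function in $C^\infty(\mathbb R^d)$.*

Thus the upper endpoint in (1) is sharp for every order and every $d\ge4$. The thresholds for $\beta,q,s$ are also optimal. Indeed, the $L^2$ bound for $\mathcal N(\nabla^m v)$ gives $M_r(u)\le Cr^{m-(d-1)/2}$ and $\nabla^mu\in L^{2d/(d-1)}$, and the bound for $u$ follows by Sobolev embedding.

The parameter $\alpha$ depends on $p$, so sharpness refers to the class of systems in Shen's theorem. We do not determine the optimal range for a fixed operator. For classical operators we prove the following.

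**Theorem 3.** *In each case below there are a bounded Lipschitz domain $\Omega\subset\mathbb R^d$ and $f\in C_c^\infty(\Omega)$ such that the solution $u\in H^m_0(\Omega)$ of $Lu=f$ satisfies (3) with some $\beta<0$.*

1. *$L=-\Delta-\gamma\nabla\operatorname{div}$, with any fixed $\gamma>-1$, $\gamma\neq0$, and $d\ge d_0(\gamma)$.*
2. *The same operator, with any $d\ge4$ and $\gamma>-1$ sufficiently close to $-1$.*
3. *$L=(-\Delta)^m$, with $m=2$, $d\ge10$, or $m\ge3$, $d\ge2m+4$.*

*In cases 1 and 2, the Agmon–Miranda maximum principle fails, and $(D)_p$ fails for large finite $p$.*

Only case 3 uses the preprint [9].

### Method

Mayboroda and Maz'ya [10] estimate the polyharmonic Green function of an arbitrary open set. They cut off a singular profile and control the remainder in the energy norm by Hardy's inequality, which does not see the geometry. They also pair the rate $|x|^\lambda$ at a point with the rate $|x|^{2m-n-\lambda}$ at infinity.

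We use this scheme to prove a lower bound in the last step of Proposition 5. That proposition uses Mosco convergence to transfer a singularity on an *arbitrary* self-similar open subset of $\mathbb R^{d-1}$ to a *Lipschitz* domain in $\mathbb R^d$ (§2).

We then build an open set with a nearly worst possible singularity (§3). It consists of rooms joined by small windows. For large $\alpha$, a solution behaves like a stress field in equilibrium, the rooms like rigid levers, and the windows like hinges. The position of one hinge sets the rate of decay.

## 2. From arbitrary open sets to Lipschitz domains

Functions are complex-valued, the dot product is bilinear, and elements of $H_0^m$ are extended by zero. For $k>2m$ and $y\in\mathbb R^k$, Hardy's inequality reads
$$\sum_{j=0}^m\big\||x-y|^{j-m}\nabla^ju\big\|_{L^2(\mathbb R^k)}\le C\|\nabla^mu\|_{L^2(\mathbb R^k)},\qquad u\in H^m(\mathbb R^k). \tag{4}$$

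We also need a standard operator version of Hurwitz's theorem.

**Lemma 4.** *Let $S_j(z)$ be holomorphic families of operators of the form $I+{}$compact on a connected open subset of $\mathbb C$, converging locally uniformly in norm to $S(z)$. Suppose $S$ is invertible somewhere, but not at $z_0$. Then for large $j$ there are $z_j\to z_0$ with $\ker S_j(z_j)\ne0$.*

*Proof.* By the analytic Fredholm theorem, $S$ is invertible on every small circle about $z_0$. Hence $S_j^{-1}$ is uniformly bounded on such a circle for large $j$. If infinitely many $S_j$ were invertible throughout the disc, the maximum principle would bound their inverses at $z_0$. Then $S(z_0)$ would be invertible. ∎

### Exponents

Fix $\Lambda>1$ and $k>2m$. Call an open set $G\subset\mathbb R^k\setminus\{0\}$ *self-similar* if $\Lambda G=G$. Let $A=\{1<|x|<\Lambda\}$ and
$$X_\lambda=\{u\in H^m_{\rm loc}(\mathbb R^k\setminus\{0\}):u(\Lambda x)=\Lambda^\lambda u(x)\},$$
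with the $H^m(A)$ norm. Let $V_\lambda(G)$ be the closure in $X_\lambda$ of the functions
$$\varphi^{[\lambda]}=\sum_{j\in\mathbb Z}\Lambda^{-j\lambda}\varphi(\Lambda^j\,\cdot),\qquad\varphi\in C_c^\infty(G).$$
By a partition of unity, $u\in X_\lambda$ belongs to $V_\lambda(G)$ exactly when $\chi u\in H_0^m(G)$ for all $\chi\in C_c^\infty(\mathbb R^k\setminus\{0\})$.

Call $\lambda$ an *exponent* of $(L,G)$ if some nonzero $u\in V_\lambda(G)$ solves $Lu=0$ in $G$. Put $\lambda^*=2m-k-\lambda$ and
$$a(u,v)=\int_A\mathbf A\nabla^mu\cdot\nabla^mv,\qquad u\in X_\lambda,\ v\in X_{\lambda^*}.$$
The integrand has degree $-k$, so $A$ may be replaced by any fundamental domain of the dilation. A change of variables gives $a(u,\varphi^{[\lambda^*]})=\mathcal E(u,\varphi)$. Thus $Lu=0$ in $G$ if and only if $a(u,\cdot)$ vanishes on $V_{\lambda^*}(G)$.

Give $X_0$ the equivalent inner product
$$(u,v)=\int_A|x|^{2m-k}\mathbf A\nabla^mu\cdot\nabla^m\bar v+u\cdot\bar v.$$
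By Leibniz's rule and Rellich's theorem,
$$a(|x|^\lambda u,|x|^{\lambda^*}\bar v)=((I+\mathcal K(\lambda))u,v),$$
where $\mathcal K(\lambda)$ is compact, polynomial in $\lambda$, and independent of $G$. Let $P_G$ be the orthogonal projection onto $V_0(G)$. The exponents are exactly the points where
$$I+P_G\mathcal K(\lambda)P_G \tag{5}$$
is not invertible. We record two facts.

- There is no exponent with $\operatorname{Re}\lambda=m-k/2$. On this line $\lambda^*=\bar\lambda$, and $a(u,\bar u)=0$ forces $u$ to be a polynomial. Since $\operatorname{Re}\lambda<0$, this polynomial is zero.
- If $\lambda$ is an exponent, so is $\lambda^*$. This holds because (5) has index zero and $\mathbf A$ is symmetric.

**Proposition 5 (transfer).** *Let $n>2m$ and $d=n+1$. Let $L$ be an operator on $\mathbb R^d$, and let $G\subset\mathbb R^n\setminus\{0\}$ be any self-similar open set. Suppose that $0\neq w\in V_\lambda(G)$, that $\operatorname{Re}\lambda>m-n/2$, and that $(x,t)\mapsto w(x)$ solves $Lw=0$ in $G\times\mathbb R$.*

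*Then for every $\beta>\operatorname{Re}\lambda$ there are a bounded Lipschitz domain $\Omega\subset\mathbb R^d$ with $0\in\partial\Omega$ and a real $f\in C_c^\infty(\Omega)$ such that the solution $u\in H_0^m(\Omega)$ of $Lu=f$ satisfies (3).*

*Proof.* **Step 1: the cylinder.** Let $\vartheta_\epsilon(x)=\vartheta(x/\epsilon)$, where $\vartheta$ is smooth, vanishes for $|x|\le1$, and equals $1$ for $|x|\ge2$. Since $\operatorname{Re}\lambda>m-n/2$, the functions $|x|^{j-m}\nabla^jw$, $j\le m$, are square integrable near $0$. Hence $\vartheta_\epsilon w\to w$ in $H^m_{\rm loc}(\mathbb R^n)$. It follows that $w\in V_\lambda(G\times\mathbb R)$, so $\lambda$ is an exponent of $(L,G\times\mathbb R)$.

**Step 2: Lipschitz graphs.** Define
$$\psi_j(x)=j|x|-j^2\operatorname{dist}(x,\mathbb R^n\setminus G),\qquad D_j=\{(x,t):t>\psi_j(x)\}.$$
Each $D_j$ is a self-similar Lipschitz graph domain. We check that $V_0(D_j)\to V_0(G\times\mathbb R)$ in the sense of Mosco.

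First, each compact subset of $G\times\mathbb R$ lies in $D_j$ for large $j$. So every element of a dense subset of $V_0(G\times\mathbb R)$ eventually belongs to $V_0(D_j)$.

Second, let $v$ be a weak limit of a subsequence of $v_j\in V_0(D_j)$, and let $\chi\in C_c^\infty(\mathbb R^d\setminus\{0\})$. We have
$$D_j\subset(G\times\mathbb R)\cup\{t>j|x|\},$$
and the last set misses $\operatorname{supp}(\chi\vartheta_\epsilon)$ for large $j$. Hence $\chi\vartheta_\epsilon v\in H_0^m(G\times\mathbb R)$. Hardy's inequality in the $x$ variables gives $|x|^{-i}\nabla^l(\chi v)\in L^2$ for $i+l\le m$. Therefore $\chi\vartheta_\epsilon v\to\chi v$ in $H^m$, and $v\in V_0(G\times\mathbb R)$.

These two facts show that $P_{D_j}\to P_{G\times\mathbb R}$ weakly, and hence strongly, since all are orthogonal projections. As $\mathcal K$ is compact, the operators (5) converge in norm, locally uniformly in the parameter. By Lemma 4, some $D=D_j$ has an exponent $\lambda_1$ with
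$$m-d/2<\operatorname{Re}\lambda_1<\beta.$$

**Step 3: cutting off the dual singularity.** Put
$$\Omega=\{|x|<1,\ \psi_j(x)<t<j+1\}.$$
This is a bounded Lipschitz domain that coincides with $D$ in $B_1$. Take a nonzero solution $U\in V_{\lambda_1^*}(D)$, where $\lambda_1^*=2m-d-\lambda_1$. Take $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. For $\varphi\in C_c^\infty(\Omega)$,
$$\mathcal E(\chi U,\varphi)=\mathcal E(\chi U,\varphi)-\mathcal E(U,\chi\varphi).$$
The combined integrand on the right vanishes outside $B_1\setminus B_{1/2}$, so this functional is bounded on $H_0^m(\Omega)$. Hence there is $Y\in H_0^m(\Omega)$ such that
$$Z=\chi U-Y$$
solves $LZ=0$ in $\Omega$.

Since $\operatorname{Re}\lambda_1^*<m-d/2$, the function $U$ has infinite energy near $0$. Thus $Z\ne0$. Choose a real $f\in C_c^\infty(\Omega)$ with $\int f\cdot Z\neq0$, and let $u\in H_0^m(\Omega)$ solve $Lu=f$.

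Set $\chi_r=\chi(\cdot/r)$ and $[v]_r=\sum_{i\le m}r^{i-m}\|\nabla^iv\|_{L^2(B_r\setminus B_{r/2})}$. For small $r$, the equations for $u$ and $Z$ give
$$\Big|\int f\cdot Z\Big|=\big|\mathcal E(u,(1-\chi_r)Z)-\mathcal E((1-\chi_r)u,Z)\big|\le C[u]_r[Z]_r .$$
By scaling for $U$ and by (4) for $Y$, we have $[Z]_r\le Cr^{m-d/2-\operatorname{Re}\lambda_1}$. The boundary Caccioppoli inequality gives $[u]_r\le Cr^{-m}\|u\|_{L^2(B_{2r})}$. Therefore $M_{2r}(u)\ge cr^{\operatorname{Re}\lambda_1}$, which implies (3). ∎

## 3. A self-similar linkage

In this section $n>2m$ and $\Lambda=2$. Put
$$\lambda_E=m-\frac n2,\qquad\kappa=m-1+\frac n2,$$
so that $\lambda^*=2\lambda_E-\lambda$.

**Proposition 6.** *For every sufficiently small $\eta>0$ there are $\alpha>0$ and a self-similar open set $G\subset\mathbb R^n\setminus\{0\}$ such that $(L_\alpha,G)$ has an exponent in the disc*
$$\mathbb D=\{|\lambda-\lambda_0|\le\eta\},\qquad\lambda_0=\lambda_E+2\eta.$$

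We assume $\eta\le1/3$. The construction has a second small parameter $\delta$, chosen after $\eta$. **Constants $c_0,C_0$ depend only on $m,n$. Constants $C$ may also depend on $\eta$, but never on $\delta$ or $\lambda$.**

### 3.1. Rooms and windows

Define
$$\zeta(\lambda)=2^{1-n-\lambda},\qquad s(\lambda)=\frac{1+\zeta(\lambda)/2}{1+\zeta(\lambda)}.$$
For real $\lambda$ we have $\frac12<s(\lambda)<1$.

Write $x=(x',x_n)$, and recall that $n\ge3$. Let $Q\subset\mathbb R^{n-1}$ be an open coordinate cube centred at $e_1$, of half-side less than $1/4$. Take it so small that $s(\lambda)e_1\notin\overline Q\cup\frac12\overline Q$ for all $\lambda\in[\lambda_E,\lambda_E+1]$. Set
$$\Sigma=\{1<|x|_\infty<2\},\qquad F=Q\times[2,4),\qquad R=(\Sigma\setminus\tfrac12\overline F)\cup F.$$

The *room* $R$ is a cubical shell with a chimney $F$ on top and a hole for the chimney of $\frac12R$. It is a connected bounded Lipschitz domain depending only on $m,n$. Its dilates $2^lR$, $l\in\mathbb Z$, are pairwise disjoint and cover $\mathbb R^n$ up to a null set.

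Put $s_1=s(\lambda_0)$ and $s_2=1$. For $j=1,2$ define
$$y_j=(s_je_1,2^j),\qquad W_j=\{|x'-s_je_1|<\delta,\ x_n=2^j\}.$$
The lower half of a small ball about $y_j$ lies in $R$, and its upper half lies in $2^jR$. Hence, for small $\delta$,
$$G=\bigcup_{l\in\mathbb Z}2^l(R\cup W_1\cup W_2)$$
is open and self-similar. The set $\partial R\cap G$ consists of four *windows*. The outer normal of $R$ is $e_n$ on $W_1$ and $W_2$, and it is $-e_n$ on $\frac12W_1$ and $\frac14W_2$.

We write $V_\lambda=V_\lambda(G)$ and compute the form $a$ associated with (2) by integrating over $R$. Set
$$\alpha=\delta^{-2\kappa-2},\qquad\|u\|_j=\|u\|_{H^j(R)},\qquad |||u|||^2=\|u\|_m^2+\alpha\|\operatorname{Div}u\|_{m-1}^2 .$$

The geometry is invariant under the reflection $x\mapsto\hat x$ that changes the sign of $x_2$. Put $\tau_2=-1$ and $\tau_i=1$ for $i\ne2$. Call an $\mathbb M$-valued field $u$, or a $\mathbb C^2$-valued field $f$, *admissible* if
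$$u_{ij}(\hat x)=-\tau_i\tau_ju_{ij}(x),\qquad\text{respectively}\qquad f_i(\hat x)=-\tau_if_i(x).$$
The corresponding involutions commute with $\operatorname{Div}$ and preserve (2). For admissible $f$ we have $\int_Rf_1=0$. The remaining force and the torque are
$$\mu(f)=\Big(\int_Rf_2,\ \int_R(x_1f_2-x_2f_1)\Big)\in\mathbb C^2.$$

### 3.2. Equilibrium of a room

We use Bogovskiĭ's theorem [1], [5, §III.3]. On a bounded Lipschitz domain, each $h\in H_0^j$, $j\ge0$, with mean zero equals $\operatorname{div}g$ for some $g\in H_0^{j+1}$ with $\|g\|_{j+1}\le C\|h\|_j$. Here $H_0^0=L^2$, and $C$ depends only on $j$ and the domain.

**Lemma 7.** *If $f\in H_0^{m-1}(R)$ is admissible and $\mu(f)=0$, there is an admissible $w\in H_0^m(R;\mathbb M)$ with $\operatorname{Div}w=f$ and $\|w\|_m\le C_0\|f\|_{m-1}$.*

*Proof.* Solve $\operatorname{Div}v=f$ row by row, with $v\in H_0^m(R;\mathbb C^{2\times n})$. Integration by parts gives
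$$\int_R(v_{12}-v_{21})=\int_R(x_1f_2-x_2f_1)=0.$$
So $v_{12}-v_{21}=\operatorname{div}g$ with $g\in H_0^{m+1}(R;\mathbb C^n)$. Let $Y$ be the matrix with rows
$$(\operatorname{div}g)e_2-\partial_2g\qquad\text{and}\qquad(-\partial_2g_2,\ \partial_1g_2,\ 0,\dots,0).$$
Then $\operatorname{Div}Y=0$ and $Y_{12}-Y_{21}=\operatorname{div}g$. Take for $w$ the admissible part of $v-Y$. ∎

Define the forces through the windows by $\Phi_j(u)=\int_{W_j}u_{2n}$, and let $\Phi=(\Phi_1,\Phi_2)$. With $\zeta=\zeta(\lambda)$, put
$$T(\lambda)=\begin{pmatrix}1-\zeta&1-\zeta^2\\ s_1(1-\zeta/2)&1-\zeta^2/4\end{pmatrix}.$$
Then
$$\det T(\lambda)=(1-\zeta)(1-\zeta/2)\big(1+\zeta/2-s_1(1+\zeta)\big).$$
Let $\mathbb D^*=\{\lambda^*:\lambda\in\mathbb D\}$. On $\mathbb D\cup\mathbb D^*$ the function $\zeta$ is injective and $|\zeta|<1$. By the choice of $s_1$, the only zero of $\det T$ there is $\lambda_0$. In particular,
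$$|T(\lambda)^{-1}|\le C\quad\text{on }\partial\mathbb D\cup\partial\mathbb D^*. \tag{6}$$

**Lemma 8.** *For $\lambda\in\mathbb D\cup\mathbb D^*$ and $u\in V_\lambda$,*
$$|\mu(\operatorname{Div}u)-T(\lambda)\Phi(u)|\le C\delta^{\kappa+1}\|u\|_m. \tag{7}$$

*Proof.* Integrate by parts in $R$. The volume terms vanish because $u_{12}=u_{21}$, and $u$ has zero trace outside the four windows. Rescaling $2^{-j}W_j$ to $W_j$ gives
$$\mu(\operatorname{Div}u)=\sum_{j=1}^2\Big((1-\zeta^j)\int_{W_j}u_{2n},\ \ \big(1-(\zeta/2)^j\big)\int_{W_j}(x_1u_{2n}-x_2u_{1n})\Big). \tag{8}$$
On $W_j$ we have $|x_1-s_j|\le\delta$ and $|x_2|\le\delta$. So the left side of (7) is at most $C\delta\sum_j\int_{W_j}|u|$.

Use the trace inequality on $B_\delta(y_j)$, and apply (4) to $u$ multiplied by a fixed cutoff near $y_j$. This gives
$$\int_{W_j}|u|\le C\delta^{n/2-1}\big(\|u\|_{L^2(B_\delta(y_j))}+\delta\|\nabla u\|_{L^2(B_\delta(y_j))}\big)\le C\delta^{\kappa}\|u\|_m,$$
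and (7) follows. ∎

**Lemma 9.** *Let $\lambda\in\partial\mathbb D\cup\partial\mathbb D^*$, and let $f\in H_0^{m-1}(R)$ be admissible. There is an admissible $w\in V_\lambda$ with $\operatorname{Div}w=f$ in $R$ and*
$$\|w\|_m\le C_0\|f\|_{m-1}+C\delta^{-\kappa}|\mu(f)|.$$

*Proof.* Fix a radial $\phi\in C_c^\infty(\{|x'|<\frac12\})$ with integral $1$, and $\chi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$. Let $h_j\in C_c^\infty(G;\mathbb M)$ have $(2,n)$ entry
$$\delta^{1-n}\phi\Big(\frac{x'-s_je_1}\delta\Big)\chi\Big(\frac{x_n-2^j}\delta\Big)$$
and all other entries zero.

The field $h_j^{[\lambda]}$ is admissible, and $\|h_j^{[\lambda]}\|_m\le C\delta^{-\kappa}$. Its divergence vanishes near the windows, so it restricts to an element of $C_c^\infty(R)$. By (8) and the symmetry of $\phi$, the vector $\mu(\operatorname{Div}h_j^{[\lambda]})$ is exactly the $j$-th column of $T(\lambda)$.

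Put $(c_1,c_2)=T(\lambda)^{-1}\mu(f)$ and $h=c_1h_1^{[\lambda]}+c_2h_2^{[\lambda]}$. By (6), $\|h\|_m\le C\delta^{-\kappa}|\mu(f)|$. Lemma 7 applies to $(f-\operatorname{Div}h)|_R$ and gives a field $w_0$. Take $w=h+w_0^{[\lambda]}$. ∎

### 3.3. A uniform estimate on the circle

**Lemma 10.** *If $\eta\le\eta_0(m,n)$ and $\delta\le\delta_0(\eta)$, then for every $\lambda\in\partial\mathbb D$ and every admissible $u\in V_\lambda$,*
$$|||u|||\le C_0\sup_{0\ne v\in V_{\lambda^*}}\frac{|a(u,v)|}{|||v|||}.$$

*Proof.* Fix a smooth real function $\varrho$ on $\mathbb R^n\setminus\{0\}$ that is even in $x_2$, vanishes near $\{|x|_\infty=1\}$, and satisfies $\varrho(2x)=\varrho(x)+1$. It is constant near each window. Put
$$\omega=4^{-(\operatorname{Re}\lambda-\lambda_E)\varrho}.$$
Then $\omega\bar u\in V_{\lambda^*}$ and $\|\omega-1\|_{C^m(\overline R)}\le C_0\eta$.

The field
$$g=\operatorname{Div}(\omega\bar u)-\omega\operatorname{Div}\bar u=\bar u\,\nabla\omega$$
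is admissible and vanishes near the windows. Hence $g|_R\in H_0^{m-1}(R)$, and $\|g\|_{m-1}\le C_0\eta\|u\|_m$.

We next estimate $\mu(g)$. The choice of $\alpha$ gives $\|\operatorname{Div}u\|_{m-1}\le\delta^{\kappa+1}|||u|||$. So (6) and (7) yield
$$|\Phi(u)|\le C\delta^{\kappa+1}|||u|||.$$
Also $\Phi_j(\omega\bar u)=\omega(y_j)\overline{\Phi_j(u)}$. Applying (7) to $\omega\bar u\in V_{\lambda^*}$, we obtain
$$|\mu(g)|\le|\mu(\operatorname{Div}(\omega\bar u))|+|\mu(\omega\operatorname{Div}\bar u)|\le C\delta^{\kappa+1}|||u|||.$$

Lemma 9 now provides $w\in V_{\lambda^*}$ with $\operatorname{Div}w=g$ in $R$ and $\|w\|_m\le(C_0\eta+C\delta)|||u|||$. Put $v=\omega\bar u-w$. Then $\operatorname{Div}v=\omega\operatorname{Div}\bar u$ in $R$. Consequently, as functions on $R$,
$$|||v-\bar u|||\le(C_0\eta+C\delta)|||u|||.$$

The field $u$ has zero Dirichlet data on the face $\{x_n=-2\}$ of $R$. Friedrichs' inequality, applied to $u$ and $\operatorname{Div}u$, gives
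$$\int_R|\nabla^mu|^2+\alpha|\nabla^{m-1}\operatorname{Div}u|^2\ge c_0|||u|||^2.$$
Thus $\operatorname{Re}a(u,v)\ge(c_0-C_0\eta-C\delta)|||u|||^2$. Choose first $\eta$ and then $\delta$ so that $C_0\eta+C\delta\le\min(1,c_0/2)$. Then $|||v|||\le2|||u|||$, and the lemma follows. ∎

### 3.4. Proof of Proposition 6

Fix $\eta\le\eta_0$. The map $\mu$ sends the admissible fields in $C_c^\infty(R)$ onto $\mathbb C^2$, and $T(\lambda_0)$ is singular. So we can fix such a field $f$, independent of $\delta$, with
$$\mu(f)\notin\operatorname{Ran}T(\lambda_0). \tag{9}$$

Let $\delta$ be small, and suppose that $\mathbb D$ contains no exponent. By (5), for each $\lambda\in\mathbb D$ there is a unique $u_\lambda\in V_\lambda$ with
$$a(u_\lambda,v)=\alpha\int_R\nabla^{m-1}f\cdot\nabla^{m-1}\operatorname{Div}v\qquad\text{for all }v\in V_{\lambda^*}.$$
It depends holomorphically on $\lambda$ in a neighbourhood of $\mathbb D$. By uniqueness, it is admissible.

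Let $\lambda\in\partial\mathbb D$. Lemma 9 gives an admissible $w\in V_\lambda$ with $\operatorname{Div}w=f$ in $R$ and $\|w\|_m\le C\delta^{-\kappa}$. Then
$$a(u_\lambda-w,v)=-\int_R\nabla^mw\cdot\nabla^mv.$$
By Lemma 10, $|||u_\lambda-w|||\le C\delta^{-\kappa}$. Hence
$$\|u_\lambda\|_m\le C\delta^{-\kappa},\qquad\|\operatorname{Div}u_\lambda-f\|_{m-1}\le C\delta.$$
Together with (7), this gives
$$|T(\lambda)\Phi(u_\lambda)-\mu(f)|\le C\delta\qquad\text{on }\partial\mathbb D.$$

The vector on the left is holomorphic in $\lambda$, so the same bound holds at $\lambda_0$. Thus $\operatorname{dist}(\mu(f),\operatorname{Ran}T(\lambda_0))\le C\delta$. For small $\delta$ this contradicts (9). ∎

## 4. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** Here $n=d-1>2m$ and $\beta>\lambda_E$. Apply Proposition 6 with $\lambda_E+3\eta<\beta$. It gives a nonzero solution $w\in V_\lambda(G)$ with $\lambda_E<\operatorname{Re}\lambda<\beta$. Viewed as a function independent of $t$, it solves $L_\alpha w=0$ in $G\times\mathbb R$. Proposition 5 completes the proof. ∎

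**Proof of Corollary 2.** The hypotheses on $p,q,s$ allow us to choose $\beta$ with
$$m-\frac{d-1}2<\beta<\min\Big\{m-1-\frac{d-1}p,\ \ m-\frac dq,\ \ -\frac ds\Big\}.$$
Take $\alpha,\Omega,f,u$ from Theorem 1. The zero extension of $u$ vanishes on a fixed fraction of $B_r$. Poincaré's inequality therefore gives $M_r(u)\le Cr^jM_r(\nabla^ju)$ for $j\le m$.

If $\nabla^mu\in L^q$, Hölder's inequality gives $M_r(u)\le Cr^{m-d/q}$. If $u\in L^s$, it gives $M_r(u)\le Cr^{-d/s}$. Both bounds contradict (3).

Let $\Gamma$ be the fundamental matrix of $L_\alpha$, and put $g=\Gamma*f\in C^\infty(\mathbb R^d)$. Suppose that $v$ solves $(D)_p$ with the Dirichlet data of $g$. Since $p>2$, it is the unique solution of $(D)_2$. By the regularity result quoted in §1, $v\in H^m(\Omega)$. So $v$ is the variational solution $g-u$, and hence $\mathcal N(\nabla^{m-1}u)\in L^p(\partial\Omega)$.

Integration along vertical segments gives
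$$\int_{\Omega\cap B_r}|\nabla^{m-1}u|^2\le Cr\int_{\partial\Omega\cap B_{Cr}}\mathcal N(\nabla^{m-1}u)^2\le Cr^{d-2(d-1)/p}.$$
Thus $M_r(u)\le Cr^{m-1-(d-1)/p}$, again contradicting (3). ∎

## 5. The Lamé and polyharmonic operators

Let $n>2m$, let $L$ be an operator on $\mathbb R^n$ with fundamental matrix $\Gamma$, and let $K\subset\mathbb R^n\setminus\{0\}$ be compact. Equip $\dot H^m(\mathbb R^n)$ with the inner product $\mathcal E(u,\bar v)$. Let $\Pi$ be the orthogonal projection onto $\mathcal H=C_c^\infty(\mathbb R^n\setminus K)^\perp$.

Fix $\chi\in C_c^\infty(\mathbb R^n\setminus\{0\})$ equal to $1$ near $K$. For a constant vector $e$, the capacitary potential is $U_e=\Pi(\chi e)$. The next lemma is a self-similar version of the iteration of obstacles used by Li [9].

**Lemma 11.** *Suppose that $e-U_e(0)=\theta e$ with $e\ne0$ and $|\theta|>1$. Then for large $\Lambda$ the set $G=\mathbb R^n\setminus(\{0\}\cup\bigcup_{l\in\mathbb Z}\Lambda^lK)$ has an exponent with $m-n/2<\operatorname{Re}\lambda<0$.*

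*Proof.* Each $v\in\mathcal H$ equals $\Gamma*Lv$, and $Lv$ is supported in $K$. Hence $|\nabla^jv|\le C_j\|v\|$ near $0$, and $|\nabla^jv|\le C_j\|v\||x|^{2m-n-j}$ near infinity. For large $\Lambda$ and $1<|z|<\Lambda^{n-2m}$, define an operator on $\mathcal H$ by
$$S_\Lambda(z)v=v+\Pi\Big(\chi\sum_{l\ne0}z^{-l}v(\Lambda^{-l}\,\cdot)\Big).$$
The bounds above show that $S_\Lambda(z)-I$ is compact and holomorphic in $z$. They also show that, as $\Lambda\to\infty$, $S_\Lambda$ converges in norm, locally uniformly in $|z|>1$, to
$$S(z)v=v+(z-1)^{-1}U_{v(0)}.$$

The limit is invertible for large $|z|$, and $S(\theta)U_e=0$ with $U_e\neq0$. Lemma 4 gives $z=z_\Lambda\to\theta$ and $v\neq0$ with $S_\Lambda(z)v=0$. Put
$$w=\sum_{l\in\mathbb Z}z^{-l}v(\Lambda^{-l}\,\cdot).$$
Then $w(\Lambda x)=z^{-1}w(x)$ and $Lw=0$ in $G$. Since $\Pi(\chi w)=S_\Lambda(z)v=0$, the field $w$ has zero Dirichlet data on $K$, and by scaling on each $\Lambda^lK$. It is nonzero because $Lw=Lv\ne0$ as distributions near $K$. Its exponent has real part $-\log|z|/\log\Lambda$, which is negative and tends to $0$. ∎

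**Proof of Theorem 3.** By Lemma 11 and Proposition 5, it suffices to find $K$ and $e$ in dimension $n=d-1$. For the Lamé system we use that $(w(x),0)$ is a solution in $n+1$ dimensions whenever $w$ is one in $n$ dimensions. The failure of $(D)_p$ then follows as in §4.

*Case 3.* By [9, Theorem 1.1], if $m=2$ and $n\ge9$, or $m\ge3$ and $n\ge2m+3$, some compact $K\subset\mathbb R^n\setminus\{0\}$ has $U_1(0)>2$. This gives $\theta<-1$.

*Cases 1 and 2.* The Lamé operator belongs to our class. For $\gamma\ge0$ use the energy density $|\nabla u|^2+\gamma(\operatorname{div}u)^2$, and for $-1<\gamma<0$ use $|\nabla u|^2+\gamma\sum\partial_iu_j\partial_ju_i$. Its fundamental matrix is
$$\Gamma(x)=c|x|^{2-n}\Big(I+(n-2)b\frac{x\otimes x}{|x|^2}\Big),\qquad b=\frac\gamma{2+\gamma}\in(-1,1),\quad c>0.$$

Let $J=\operatorname{diag}(\epsilon,\epsilon,1,\dots,1)$, and let $\sigma$ be surface measure on $S^{n-1}$. The potential $\int\Gamma(J(x-\xi))\,d\sigma(\xi)$ is constant for $|x|\le1$. This is Newton's argument: the gradient of the kernel is odd and homogeneous of degree $1-n$, so the two ends of each chord through $x$ cancel. The constant matrix is
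$$P_\epsilon=\int\Gamma(J\xi)\,d\sigma(\xi).$$

As $\epsilon\to0$, the integral $\int|J\xi|^{2-n}d\sigma$ tends to infinity, whereas
$$\int\epsilon^2|J\xi|^{-n}d\sigma\le C\int_{\mathbb R^{n-2}}\epsilon^2(\epsilon^2+|y|^2)^{-n/2}dy\le C.$$
Consider the average of $J\xi\otimes J\xi/|J\xi|^2$ with weight $|J\xi|^{2-n}$. It is diagonal with trace $1$, its last $n-2$ entries are equal, and its first two tend to $0$. Therefore positive multiples of $P_\epsilon^{-1}$ converge to
$$E=\operatorname{diag}(1+b,1+b,1,\dots,1).$$

Take $e=2e_1+e_3$. We claim that some unit vector $y$ satisfies
$$e\cdot Ee+(n-2)\,b\,(y\cdot e)(y\cdot Ee)<0. \tag{10}$$

- In case 1, $b\ne0$, so $e$ and $Ee$ are linearly independent. Choose $y\in\operatorname{span}(e_1,e_3)$, independently of $n$, with $b(y\cdot e)(y\cdot Ee)<0$. Then (10) holds for large $n$.
- In case 2, take $y=(e_1+e_3)/\sqrt2$. As $b\to-1$, the left side of (10) tends to $1-\frac32(n-2)<0$.

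Since (10) is an open condition, we may assume that $y$ is not parallel to $e$. Fix $\epsilon$ so small that $e\cdot\Gamma(y)P_\epsilon^{-1}e<0$.

Let $O$ be the orthogonal map that fixes $e$ and equals $-I$ on $e^\perp$. For small $\delta$, put
$$K^+=y+\delta J\overline{B_1},\qquad K^-=OK^+,\qquad K=K^+\cup K^-,$$
$$U^+(x)=\delta^{n-2}\int\Gamma(x-y-\delta J\xi)P_\epsilon^{-1}e\,d\sigma(\xi),\qquad U^-(x)=OU^+(Ox).$$
Then $U^\pm\in\mathcal H$ and $U^\pm=e$ on $K^\pm$. Also $U^\pm=O(\delta^{n-2})$ in $C^1$ near $K^\mp$.

Let $\chi^\pm$ be cutoffs at scale $\delta$ equal to $1$ near $K^\pm$. The field $U^++U^--\chi^+U^--\chi^-U^+$ equals $e$ on $K$, so
$$U_e=U^++U^--\Pi(\chi^+U^-+\chi^-U^+).$$
The last term has norm $O(\delta^{3(n-2)/2})$. By interior estimates, its value at $0$ obeys the same bound. Hence
$$e\cdot U_e(0)=2\delta^{n-2}\big(e\cdot\Gamma(y)P_\epsilon^{-1}e+o(1)\big)<0$$
for small $\delta$. By symmetry, $U_e(0)$ is fixed by $O$, so it is a multiple of $e$. Thus $e-U_e(0)=\theta e$ with $\theta>1$. ∎
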